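\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\curl}{{\rm curl}\,}
\newcommand{\supp}{{\rm supp}\,}
\renewcommand{\div}{{\rm div}\,}
\def\d{\partial}
\allowdisplaybreaks

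\title{Global exact controllability of a compressible gas\\ by a heat source alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\small We study the control of an ideal gas on the torus $\T^d$, $d\geq2$, when the only control is a scalar heat source. There is no external force and no gravity, and the gas may be viscous or inviscid.

For the full compressible system, we prove that any two smooth states with the same mass and momentum can be joined exactly, in any time, by a smooth solution. For the zero-Mach number system, we prove that a source supported in an arbitrary open set brings any smooth isothermal flow exactly to a uniform one, again in any time. Every other isothermal flow with the same momentum can be reached as well: exactly in the inviscid case, approximately in the viscous one.

Both results come from a Nash iteration based on fast oscillations in time, which converges in $C^\infty$ and replaces any applied stress by a perturbation of the density and of the pressure.}

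\medbreak
\noindent\textbf{Keywords.} {\small Navier-Stokes-Fourier system; zero-Mach number system; exact controllability; heat source; Nash iteration; return method.}

\medbreak
\noindent\textbf{Mathematics Subject Classification (2020).} {\small Primary: 93B05. Secondary: 35Q35, 76N25, 93C20.}

\section{Introduction}

A gas which receives heat at the rate $Q$ per unit volume, and on which no external force acts, is described by the system
\begin{equation}\label{eq:full}
\left\{\begin{array}{rcl}
\d_t\rho+\div(\rho v)&=&0,\\
\d_t(\rho v)+\div(\rho v\otimes v)-\div S+\nabla p&=&0,\\
\d_t(\rho e)+\div(\rho e v)-\div(k\nabla\vartheta)+p\,\div v&=&S:\nabla v+Q.
\end{array}\right.
\end{equation}
The unknowns are the density $\rho>0$, the velocity $v\in\R^d$ and the temperature $\vartheta>0$. They depend on $t\in[0,T]$ and on $x\in\T^d=(\R/2\pi\Z)^d$, with $d\geq2$. The gas is ideal and Newtonian, so that in suitable units
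$$
p=\rho\vartheta,\qquad e=C_v\vartheta,\qquad S=2\mu\,(Dv)^\circ+\zeta\,(\div v)\,\Id .
$$
Here $C_v>0$ is a constant, $Dv$ is the symmetric part of $\nabla v$, and $X^\circ$ is the trace-free part of a matrix $X$. The viscosities $\mu=\mu(\rho)$, $\zeta=\zeta(\rho)$ and the conductivity $k=k(\vartheta)$ are smooth. Each of them is either positive everywhere or identically zero, so the Euler and Euler-Fourier systems are included.

When the Mach number is small, the pressure is formally uniform at leading order, and viscous heating is negligible. If $Q$ has zero average, this uniform pressure is also constant in time, say equal to $1$. Setting $C_p=C_v+1$, one obtains the \emph{zero-Mach number system}
\begin{equation}\label{eq:zM}
\left\{\begin{array}{rcl}
\d_t\rho+\div(\rho v)&=&0,\\
\d_t(\rho v)+\div(\rho v\otimes v)-\div S+\nabla\Pi&=&0,\\
C_p\,\div v-\div(k\nabla\vartheta)&=&Q,\qquad\vartheta=1/\rho,
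\end{array}\right.
\end{equation}
in which $\Pi$ is a Lagrange multiplier. For this system we suppose $k>0$. The limit is studied in \cite{Al}; for the Cauchy problem with $Q=0$, see \cite{DL} in the viscous case and \cite{FL} in the inviscid one.

\smallbreak
We ask which states can be reached by choosing $Q$. The linear theory is of no help here: if one linearizes either system around a constant state, the vorticity solves a closed equation in which $Q$ does not appear. Heat acts on the vorticity only through nonlinear terms, such as the baroclinic torque $\rho^{-2}\nabla\rho\wedge\nabla p$.

It is convenient to reformulate the question. In both systems, the last equation may be read as a definition of $Q$. What is left is the case $R=0$ of
\begin{equation}\label{eq:R}
\left\{\begin{array}{rcl}
\d_t\rho+\div(\rho v)&=&0,\\
\d_t(\rho v)+\div(\rho v\otimes v)-\div S+\nabla p&=&\div R,
\end{array}\right.
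\end{equation}
where $p$ is now a free unknown and $R$ is a field of symmetric matrices. We regard $R$ as a fictitious applied stress. We shall first control the gas by means of $R$, and then remove $R$.

\smallbreak
We now review what is known. For \emph{incompressible} fluids, global controllability was obtained with the return method by Coron \cite{Co} and Glass \cite{Gl} for the Euler equations. The Navier-Stokes equations without boundary were treated by Coron and Fursikov \cite{CF} and by Fursikov and Imanuvilov \cite{FI}. Agrachev and Sarychev \cite{AS} showed that fast oscillations of a degenerate control generate new directions through the quadratic term. Coron and Lissy \cite{CL} proved local null controllability in dimension three with one scalar force, by eliminating fictitious controls in the spirit of Gromov \cite{Gr}. Global results with a scalar force have appeared very recently, see \cite{HLZZ,Sm}.

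For \emph{compressible} fluids in several dimensions, Ervedoza, Glass and Guerrero \cite{EGG} proved local exact controllability of the isentropic Navier-Stokes equations around constant states with non-zero velocity. Molina \cite{Mo} treated the non-isentropic case. In these works the controls act on all the unknowns. Nersisyan \cite{Ne} proved global approximate controllability of the compressible Euler equations by a finite-dimensional force in the momentum equation.

Global control by \emph{heat alone} was first achieved by Nersesyan and Rissel \cite{NR}, whose work is the closest to ours and who describe the general question as widely open. They prove approximate controllability of the Boussinesq system on $\T^2$ by a source supported in a horizontal strip; see \cite{Ri} for a channel. In that model gravity turns temperature into a force, through a linear term. Without gravity, it is known in physics that oscillations in a gas of variable density drive a mean flow (see e.g. \cite{CMD}). However, we are not aware of any controllability result by a heat source alone for \eqref{eq:full} or \eqref{eq:zM} with $d\geq2$, even a local or an approximate one.

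\smallbreak
We show that System \eqref{eq:full} is \emph{exactly} controllable by $Q$, in any time and between arbitrary smooth states. The only obstructions are the conservation of mass and momentum. For System \eqref{eq:zM} and isothermal data, we show that $Q$ may moreover be confined to an arbitrarily small open set.

The removal of $R$ uses Nash's spirals \cite{Na} in an iteration on the stress, as in the convex integration schemes surveyed in \cite{DS}. Correcting each step to high order in order to gain regularity is an idea of K\"all\'en \cite{Ka}, and absorbing errors by inverting a time derivative is the role of the temporal corrector of \cite{BV}. In our setting the pressure is free and the density can move. This lets us oscillate much faster in time than in space, and the iteration then converges in $C^\infty$.

\medbreak
The plan is as follows.

Section \ref{s:results} contains the two controllability results, Theorems \ref{th:full} and \ref{th:loc}, and the statement on the removal of the stress, Theorem \ref{th:stress}.

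Section \ref{s:tools} gathers the tools we need.

Theorem \ref{th:stress} is proved in Section \ref{s:stress}, and the other two theorems are deduced from it in Section \ref{s:control}.

The appendix deals with the uniqueness of smooth solutions.

\section{Main results}\label{s:results}

We start with System \eqref{eq:full}. Whatever $Q$ is, the integrals of $\rho$ and $\rho v$ do not depend on time. An initial state $(\rho_0,v_0,\vartheta_0)$ and a target $(\rho_1,v_1,\vartheta_1)$ must therefore satisfy
\begin{equation}\label{compat}
\int_{\T^d}\rho_0=\int_{\T^d}\rho_1,\qquad\int_{\T^d}\rho_0v_0=\int_{\T^d}\rho_1v_1 .
\end{equation}
No other condition is needed.

\begin{thm}\label{th:full}
Let $T>0$. Let $(\rho_i,v_i,\vartheta_i)\in C^\infty(\T^d)$, $i=0,1$, satisfy $\rho_i>0$, $\vartheta_i>0$ and \eqref{compat}. Then there exists $Q\in C^\infty([0,T]\times\T^d)$ such that System \eqref{eq:full} with initial datum $(\rho_0,v_0,\vartheta_0)$ has a unique smooth solution on $[0,T]\times\T^d$ with $\rho>0$ and $\vartheta>0$, and
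$$
(\rho,v,\vartheta)(T)=(\rho_1,v_1,\vartheta_1).
$$
\end{thm}

\begin{rem}
The source both heats and cools. If $k$ is constant and only $(\rho_1,v_1)$ is prescribed, one can take $Q>0$. Indeed, adding a function $P(t)$ to the pressure does not affect $(\rho,v)$, and it adds $C_vP'+P\,(C_p\div v-k\Delta\rho^{-1})$ to $Q$. It suffices to choose $P=e^{ct}-1$ with $c$ large.
\end{rem}

One cannot localize $Q$ in Theorem \ref{th:full} in general, since the Euler equations have finite speed of propagation. This obstruction disappears at zero Mach number. If $\rho=\vartheta=1$ and $Q=0$, System \eqref{eq:zM} reduces to the incompressible Euler or Navier-Stokes equations. The next result says that a small heater is enough to steer such flows.

\begin{thm}\label{th:loc}
Let $T>0$ and let $\omega\subset\T^d$ be open and non-empty. Let $u_0,u_1\in C^\infty(\T^d)$ be divergence-free fields with the same average, and let $j\in\N$, $\eps>0$. Then there exists $Q\in C^\infty_c(\,]0,T[\,\times\omega)$, with zero average at each time, such that System \eqref{eq:zM} with initial datum $(\rho,v)(0)=(1,u_0)$ has a unique smooth solution $(\rho,v,\nabla\Pi)$ on $[0,T]\times\T^d$ with $\rho>0$, and
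$$
\rho(T)=1,\qquad\|v(T)-u_1\|_{C^j}\leq\eps .
$$
If $\mu\equiv0$, or if $u_1$ is constant, one can choose $Q$ so that $v(T)=u_1$.
\end{thm}

\begin{rem}
There is no restriction on the size of the velocities in Theorem \ref{th:loc}. In particular, any smooth three-dimensional flow with zero average can be stopped. On the other hand, the initial and final temperatures are uniform, and we do not treat general temperatures with a localized source. In both theorems $Q$ oscillates rapidly, and we give no estimate of its size.
\end{rem}

Finally, we state the result behind both theorems. For an open set $W\subset\R\times\T^d$, we denote by $C^\infty_0(W)$ the space of smooth functions which vanish, with all their derivatives, outside $W$. We write $\Sym$ for the space of symmetric $d\times d$ matrices.

\begin{thm}{\bf[Removal of the stress]}\label{th:stress}
Let $W\subset\,]0,T[\,\times\T^d$ be open. Let $(\bar\rho,\bar v,\bar p)$ be a smooth solution of \eqref{eq:R} on $[0,T]\times\T^d$, with $\bar\rho>0$ and $R\in C^\infty_0(W;\Sym)$. Then there exists a smooth solution $(\rho,v,p)$ of \eqref{eq:R} with $R=0$, such that $\rho>0$ and
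$$
(\rho-\bar\rho,\;v-\bar v,\;p-\bar p)\in C^\infty_0(W).
$$
\end{thm}

Throughout, $a\lesssim b$ stands for $a\leq Cb$, where $C$ does not depend on the large or small parameters of the construction. We write $\|\cdot\|_\infty$ for the supremum over all variables.

\section{Some tools}\label{s:tools}

In our construction one time derivative will weigh as much as ten space derivatives. For $f$ defined on $\R\times\T^d$ and $N\geq1$, we set
$$
|f|_{j,N}:=\max_{i+|\alpha|\leq j}N^{-10i-|\alpha|}\,\|\d_t^i\d_x^\alpha f\|_\infty .
$$
This norm is non-increasing in $N$. Given an integer $K\geq1$, fix $\varphi\in C_c^\infty(\R^{1+d})$ with integral $1$ and with vanishing moments of orders $1,\dots,K-1$. For $M\geq1$, let $f^\flat$ be the convolution of $f$ with $M^{10+d}\varphi(M^{10}t,Mx)$.

\begin{lemma}\label{l:moll}
Let $1\leq N\leq M$ and $j\in\N$. With constants independent of $N$ and $M$, one has
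$$
|fg|_{j,N}\lesssim|f|_{j,N}|g|_{j,N},\qquad|f^\flat|_{j,M}\lesssim\|f\|_\infty,\qquad\|f-f^\flat\|_\infty\lesssim(N/M)^K|f|_{K,N}.
$$
If $f$ takes its values in a fixed compact interval on which $G$ is smooth, then $|G(f)|_{j,N}\lesssim1+|f|_{j,N}$.
\end{lemma}

The first three bounds follow from Leibniz's rule, Young's inequality and Taylor's formula. The last one is the usual tame estimate in $C^j(\R^{1+d})$, applied after rescaling the variables.

\smallbreak
Next we introduce a fast time $\tau\in\R/2\pi\Z$. A \emph{profile} is a smooth function $f(t,x,\tau)$, and $\langle f\rangle$ denotes its average in $\tau$.

\begin{defin}\label{d:O}
For a profile $f$ and a number $a>0$, both depending on the parameters, we write $f=\cO(a)$ if
$$
\|\d_t^i\d_x^\alpha\d_\tau^lf\|_\infty\leq C_{i,\alpha,l}\,M^{10i+|\alpha|}\,a\qquad\hbox{for all }i,\alpha,l.
$$
\end{defin}

Thus $\cO(a)\cO(b)=\cO(ab)$ and $\nabla\cO(a)=\cO(Ma)$. Let $\lambda\geq M^{10}$. On functions of the form $f(t,x,\lambda t)$, the time derivative acts as $\cD:=\d_t+\lambda\d_\tau$, and $\cD\,\cO(a)=\cO(\lambda a)$. On profiles with $\langle f\rangle=0$, where $\d_\tau$ is invertible, we define
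$$
Jf:=\sum_{i=0}^{K-1}(-\d_t)^i(\lambda\d_\tau)^{-i-1}f .
$$
The operator $J$ commutes with derivatives, preserves the condition $\langle f\rangle=0$, and does not enlarge supports in $(t,x)$. Since $\cD J=\Id-(-\d_t)^K(\lambda\d_\tau)^{-K}$, we have
\begin{equation}\label{est:J}
f=\cO(a),\ \ \langle f\rangle=0\quad\Longrightarrow\quad Jf=\cO(a/\lambda),\quad\cD Jf-f=\cO\bigl((M^{10}/\lambda)^Ka\bigr).
\end{equation}

We shall also need to recognize the forces which come from a stress. If $f$ has zero average on $\T^d$, then
\begin{equation}\label{antidiv}
f=\div R\qquad\hbox{with}\qquad R=2D\Delta^{-1}f-(\Delta^{-1}\div f)\,\Id .
\end{equation}
For a force supported in an open cube $B\subset\R^d$, one must also consider the torque
$$
\cT(f):=\int_B(x\otimes f-f\otimes x)\,dx ,
$$
which vanishes if $f=\div R$ with $R\in C^\infty_c(B;\Sym)$. The converse is well known (see e.g. \cite{IO}).

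\begin{lemma}\label{l:div}
Let $I$ be an open interval and $f\in C_c^\infty(I\times B;\R^d)$. If $\int f(t)\,dx=0$ and $\cT(f(t))=0$ for all $t$, then $f=\div R$ for some $R\in C^\infty_c(I\times B;\Sym)$.
\end{lemma}

\begin{proof}
By the Poincar\'e lemma with compact supports, a function in $C_c^\infty(I\times B)$ with zero space integral is the divergence of a field in $C_c^\infty(I\times B)$. Hence $f_i=\d_jX_{ij}$. The antisymmetric part of $X$ has zero integral, because $\cT(f)=0$. It can therefore be written as $\d_lY_{ijl}$, with $Y_{ijl}=-Y_{jil}$. Then $R_{ij}=\frac12(X_{ij}+X_{ji})+\d_l(Y_{ilj}+Y_{jli})$ is a solution.
\end{proof}

The following spectral inequality goes back to Lebeau and Robbiano \cite{LR}; see \cite{JL} for this form.

\begin{prop}\label{p:spectral}
Let $B_0\subset\T^d$ be open and non-empty. There exists $C$ such that, for all $N\geq1$ and all trigonometric polynomials $f$ with frequencies in $\{|\xi|\leq N\}$,
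$$
\|f\|_{L^2(\T^d)}\leq Ce^{CN}\|f\|_{L^2(B_0)}.
$$
\end{prop}

Lastly, the solutions which we construct are determined by the data and by the control. The proof of this fact is postponed to the appendix.

\begin{lemma}\label{l:uniq}
For given smooth initial data and $Q$, each of the systems \eqref{eq:full} and \eqref{eq:zM} has at most one smooth solution on $[0,T]\times\T^d$ with $\rho,\vartheta>0$ (up to a function of time in $\Pi$).
\end{lemma}

\section{Proof of the removal of the stress}\label{s:stress}

This section contains the proof of Theorem \ref{th:stress}. We reduce it to one equation for a matrix-valued potential, which we then solve by iteration.

\subsection{The equation for the potential}

We use the unknown $U=(\rho,m)$, with $m=\rho v$, and we denote by $F(U)=\rho v\otimes v-S$ the momentum flux. All we need to know about $F$ is that
\begin{equation}\label{F}
F(U)=\frac{m\otimes m}{\rho}+\Bigl(\hbox{terms of the form }G(\rho)\,\d_im_j\ \hbox{ or }\ G(\rho)\,m_j\,\d_i\rho\Bigr),
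\end{equation}
with functions $G$ which are smooth on $]0,+\infty[$. We extend $\bar U=(\bar\rho,\bar\rho\bar v)$ to $\R\times\T^d$ so that it is bounded with all its derivatives and $\bar\rho\geq2\rho_*>0$. We extend $R$ by zero.

For $A\in C^\infty_0(W;\Sym)$ with $\|\div\div A\|_\infty\leq\rho_*$, we set
$$
V(A):=(\div\div A,\,-\d_t\div A),\qquad U:=\bar U+V(A).
$$
Then $\rho\geq\rho_*$, the continuity equation still holds on $[0,T]$, and
$$
\d_tm+\div F(U)+\nabla\bar p=\div\bigl(R-\d_t^2A+F(U)-F(\bar U)\bigr).
$$
The tensor on the right belongs to $C_0^\infty(W)$, and its trace can be absorbed in the pressure. It is therefore enough to solve
\begin{equation}\label{eq:A}
E(A):=\bigl[R-\d_t^2A+F(\bar U+V(A))-F(\bar U)\bigr]^\circ=0 .
\end{equation}

Let $W_r$ be the set of points at distance greater than $r$ from the complement of $W$. For $n\in\N$, let $K_n:=4(n+1)(n+50)$. Given an integer $N\geq1$, we say that $A$ has \emph{property $(H_{n,N})$} if
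\begin{align}
&\supp A\subset W_{N^{-1/4}},\qquad\|\div\div A\|_\infty\leq\rho_*-N^{-1},\qquad\|m\|_\infty\leq N^2,\label{H1}\\
&|A|_{K_n+3,N}\leq N,\qquad\|E(A)\|_\infty\leq N^{1-n/4}.\label{H2}
\end{align}

\begin{prop}\label{p:step}
For each $n\in\N$ there exist $N_n^*$ and constants $C_{j,n}$, $j\in\N$, for which the following holds. Let $N\geq N_n^*$ and let $A$ have property $(H_{n,N})$. Then there exist an integer $N_+\in[2N,N^2]$ and $A'\in C_c^\infty(W;\Sym)$ such that $A+A'$ has property $(H_{n,N_+})$, and moreover
\begin{align}
|A'|_{j,N_+}&\leq C_{j,n}\,N^{-1-n/8}\quad\hbox{for all }j,\label{est:A'}\\
\|E(A+A')\|_\infty&\leq N_+^{1-(n+1)/4}.\label{est:E+}
\end{align}
\end{prop}

\subsection{Proof of the inductive step}

We fix $n$ and put
$$
\sigma=\frac1{4(n+1)},\qquad q=n+10,\qquad K=K_n,\qquad\hbox{so that}\quad\sigma K=q+40 .
$$
The scales and amplitudes are
$$
M=N^{1+\sigma},\quad N_+=\lceil N^{1+2\sigma}\rceil,\quad\lambda=N_+^{10},\quad r=N^{-1/4},\quad\delta=N^{1-n/4},\quad\eta=(\delta N)^{1/2}.
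$$
We shall repeatedly use that
\begin{equation}\label{param}
\eta=N^{1-n/8}\leq N,\qquad M\leq N^2,\qquad\lambda\geq N^{10},\qquad(M^{10}/\lambda)^K\leq N^{-q}.
\end{equation}
In this subsection all constants, including those of Definition \ref{d:O}, may depend on $n$, $\bar U$, $R$ and the coefficients, but not on $N$ or $A$. The integer $N$ is taken large with respect to finitely many of them. We write $E=E(A)$.

\subsubsection{Step 1 -- Smoothing}

By \eqref{H2}, we have $|U|_{K+1,N}\lesssim N^{12}$, hence $|\nabla U|_{K,N}\lesssim N^{13}$, and also $|\d_t^2A|_{K,N}\lesssim N^{21}$. Then \eqref{F} and Lemma \ref{l:moll} give $|E|_{K,N}\lesssim N^{40}$. Since $(N/M)^K=N^{-q-40}$, the same lemma yields
\begin{equation}\label{est:moll}
\|U-U^\flat\|_\infty+\|\nabla(U-U^\flat)\|_\infty+\|E-E^\flat\|_\infty\lesssim N^{-q},
\end{equation}
together with
$$
\rho^\flat=\cO(1),\qquad m^\flat=\cO(N^2),\qquad E^\flat=\cO(\delta).
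$$
In particular $\rho^\flat\geq\rho_*/2$.

We choose two cut-off functions whose derivatives of order $j$ are bounded by $C_jr^{-j}$. The first one, $\chi_1$, equals $1$ on $W_r$ and is supported in $W_{r/2}$. The second one, $\chi$, equals $1$ on $W_{r/2}$ and is supported in $W_{r/4}$. Both are $\cO(1)$.

Outside $W_r$ we have $E=R^\circ$, and there $|R|\lesssim r^{4q}=N^{-q}$ by Taylor's formula, because $R\in C_0^\infty(W)$. Consequently $\widetilde E:=\chi_1E^\flat$ is trace-free and satisfies
\begin{equation}\label{est:Etilde}
\widetilde E=\cO(\delta),\qquad\|E-\widetilde E\|_\infty\lesssim N^{-q}.
\end{equation}

\subsubsection{Step 2 -- The principal oscillation}

A scalar potential does not contribute to the term $(\d_t^2A)^\circ$ of \eqref{eq:A}. It may therefore oscillate in time as fast as we wish. We choose it so that the average of the quadratic term cancels $\widetilde E$.

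Let $\Xi$ consist of the vectors $e_i$ of the canonical basis and of the vectors $e_i\pm e_j$, $i<j$. Then $\sum_{\xi\in\Xi}\xi\otimes\xi=(2d-1)\Id$, and there are linear forms $\ell_\xi$ such that $X=\sum_\xi\ell_\xi(X)\,\xi\otimes\xi$ for all $X\in\Sym$. We fix distinct positive integers $j_\xi$, and we define
$$
h_\xi:=-\frac{\ell_\xi(\rho^\flat\widetilde E)}{2\eta},\qquad a_\xi:=\eta\chi+h_\xi,\qquad
g:=\frac{\sqrt2}{N}\sum_{\xi\in\Xi}a_\xi\cos(N\xi\cdot x-j_\xi\tau).
$$
As $\delta/\eta=\eta/N$, we have $h_\xi=\cO(\eta/N)$. Hence $g=\cO(\eta/N)$ and $\nabla g=\cO(\eta N^\sigma)$, while $\langle g\rangle=0$. Orthogonality in $\tau$ and the identity $\chi h_\xi=h_\xi$ give
\begin{align*}
\langle\nabla g\otimes\nabla g\rangle&=\sum_\xi\bigl(a_\xi^2\,\xi\otimes\xi+N^{-2}\nabla a_\xi\otimes\nabla a_\xi\bigr)\\
&=(2d-1)\eta^2\chi^2\,\Id-\rho^\flat\widetilde E+\sum_\xi\bigl(h_\xi^2\,\xi\otimes\xi+N^{-2}\nabla a_\xi\otimes\nabla a_\xi\bigr).
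\end{align*}
The last sum is bounded by $C\eta^2N^{-2}(1+r^{-2}+N^{2\sigma})$. Since $\eta^2N^{-2}=\delta/N$ and $\sigma\leq1/4$, we obtain
\begin{equation}\label{est:cancel}
\bigl\|\widetilde E+\langle\nabla g\otimes\nabla g\rangle^\circ/\rho^\flat\bigr\|_\infty\lesssim\delta N^{-1/2}.
\end{equation}

\subsubsection{Step 3 -- The correctors}

The oscillation also produces terms which are much larger than $\delta$, but which have zero average in $\tau$. We cancel them by means of $\d_t^2A$. For a $\Sym$-valued profile $Z$ with $\langle Z\rangle=0$, we set
$$
\cA(Z):=(Jg)\,\Id+J^2Z,\qquad\cV(Z)=(\varrho,w):=\bigl(\div\div\cA(Z),\,-\cD\,\div\cA(Z)\bigr),
$$
$$
\Phi(Z):=F(U^\flat+\cV(Z))-F(U^\flat).
$$
If $Z=\cO(z)$, then by \eqref{est:J} the term $J^2Z$ contributes $\cO(M^2z/\lambda^2)$ to $\varrho$ and $\cO(Mz/\lambda)$ to $w$. The term $(Jg)\Id$ contributes $\Delta Jg=\cO(M^2\eta/(N\lambda))$ to $\varrho$ and $-\nabla\cD Jg$ to $w$. In view of \eqref{est:J} and \eqref{param}, for $Z=\cO(N^5\eta)$ we get
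\begin{equation}\label{est:V}
\varrho=\cO(\eta N^{-7}),\qquad w=-\nabla g+\cO(\eta N^{-3})=\cO(\eta N^\sigma).
\end{equation}
Similarly, $Z-Z'=\cO(z)$ implies $\cV(Z)-\cV(Z')=\cO(N^{-8}z)$.

Every state at which we now evaluate $F$ has a density which is $\cO(1)$ and at least $\rho_*/4$, and a momentum which is $\cO(N^2)$. Each space derivative costs a factor $M\leq N^2$. Inspecting the three kinds of terms in \eqref{F}, we see that if two such states differ by $\cO(a)$, their fluxes differ by $\cO(N^4a)$. Therefore, for $Z,Z'=\cO(N^5\eta)$,
\begin{equation}\label{est:Phi}
\Phi(Z)=\cO(N^5\eta),\qquad\hbox{and}\qquad Z-Z'=\cO(z)\ \Longrightarrow\ \Phi(Z)-\Phi(Z')=\cO(N^{-4}z).
\end{equation}

We define $Z_0=0$ and $Z_{i+1}=\Phi(Z_i)-\langle\Phi(Z_i)\rangle$ for $0\leq i\leq q$. The number of iterations does not depend on $N$, so the loss of derivatives and the growth of the constants are harmless. By \eqref{est:Phi} we have $Z_i=\cO(N^5\eta)$ and $Z_{i+1}-Z_i=\cO(N^{5-4i}\eta)$. From now on $Z:=Z_q$. Using \eqref{est:J} twice, we find
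\begin{equation}\label{est:osc}
\Phi(Z)-\langle\Phi(Z)\rangle-\cD^2J^2Z=(Z_{q+1}-Z_q)+\bigl(Z-(\cD J)^2Z\bigr)=\cO(N^{6-q}).
\end{equation}

It remains to compute $\langle\Phi(Z)\rangle$. We expand \eqref{F} around $U^\flat$. The part which is linear in $(\varrho,w)$ has zero average, since $U^\flat$ does not depend on $\tau$ and $\langle\cV(Z)\rangle=0$. Apart from $w\otimes w/\rho^\flat$, each of the other terms contains a factor $\varrho$ and a second factor $\varrho$ or $w$, possibly differentiated. By \eqref{est:V}, these terms are $\cO(N^4\cdot\eta N^{-7}\cdot\eta N)=\cO(\eta^2N^{-2})$. Also $w\otimes w=\nabla g\otimes\nabla g+\cO(\eta^2N^{-2})$. Hence \eqref{est:cancel} gives
\begin{equation}\label{est:mean}
\bigl\|\widetilde E+\langle\Phi(Z)\rangle^\circ\bigr\|_\infty\lesssim\delta N^{-1/2}.
\end{equation}

\subsubsection{Step 4 -- The new error}

We take $A'(t,x):=\cA(Z)(t,x,\lambda t)$, and we evaluate all profiles at $\tau=\lambda t$. Then $V':=V(A')=\cV(Z)$ and $(\d_t^2A')^\circ=(\cD^2J^2Z)^\circ$. It follows that
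\begin{align*}
E(A+A')={}&(E-\widetilde E)+\bigl(\widetilde E+\langle\Phi(Z)\rangle^\circ\bigr)+\bigl[\Phi(Z)-\langle\Phi(Z)\rangle-\cD^2J^2Z\bigr]^\circ\\
&+\bigl[F(U+V')-F(U^\flat+V')\bigr]^\circ-\bigl[F(U)-F(U^\flat)\bigr]^\circ .
\end{align*}
The first line is estimated by \eqref{est:Etilde}, \eqref{est:mean} and \eqref{est:osc}. By \eqref{F} and \eqref{est:moll}, the second line is bounded by $CN^{4-q}$. Since $N^{6-q}\leq\delta N^{-1/2}$, we arrive at
$$
\|E(A+A')\|_\infty\lesssim\delta N^{-1/2}=N^{\gamma-1/4},\qquad\gamma:=1-(n+1)/4 .
$$
If $\gamma\geq0$, then $N_+^\gamma\geq N^\gamma$. If $\gamma<0$, then $2\sigma|\gamma|\leq1/8$, and so $N_+^\gamma\geq2^\gamma N^{\gamma-1/8}$. In both cases \eqref{est:E+} holds for $N$ large.

Next, $\cA(Z)=\cO(\eta/(N\lambda))$. As $M\leq N_+$ and $\lambda=N_+^{10}$, this implies \eqref{est:A'}. In particular $|A+A'|_{K+3,N_+}\leq N+C\leq N_+$, so \eqref{H2} holds with $N_+$ in place of $N$.

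Finally, $g$ and all the $Z_i$ vanish outside $\supp\chi\subset W_{r/4}$, and so does $A'$. For $N$ large we have $r/4\geq N_+^{-1/4}$ and $2N\leq N_+\leq N^2$. By \eqref{est:V}, the density changes by at most $CN^{-6}\leq N^{-1}-N_+^{-1}$, and the momentum by at most $CN^{5/4}\leq N_+^2-N^2$. This gives \eqref{H1}, and Proposition \ref{p:step} is proved.

\subsection{Convergence of the scheme}

Enlarging $N^*_n$ if necessary, we may assume that $N_n^*\geq C_{j,n}$ for all $j\leq n$. We start from $A=0$, which has property $(H_{0,N})$ for some $N\geq N_0^*$.

Suppose that we have reached $(H_{n,N})$ with $N\geq N_n^*$. We apply Proposition \ref{p:step} repeatedly, with the same $n$. At each step $N$ at least doubles. By \eqref{est:A'}, the quantity $|A|_{K_{n+1}+3,N}$ remains bounded along these steps. In view of \eqref{est:E+}, after finitely many of them we reach $(H_{n+1,N})$ with $N\geq N_{n+1}^*$. We then pass to the level $n+1$, and so on.

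In this way we obtain an infinite sequence of increments $A'$, along which $n\to+\infty$ and $N$ grows at least geometrically. Fix $j\in\N$. As soon as $n\geq160j+8$, estimate \eqref{est:A'} gives
$$
\|A'\|_{C^j}\leq N_+^{10j}\,C_{j,n}\,N^{-1-n/8}\leq N^{20j-n/8}\leq N^{-1}.
$$
Thus the sum of the increments converges in every $C^j$ to some $A\in C_0^\infty(W;\Sym)$. By \eqref{H1} and \eqref{H2}, the limit satisfies $\|\div\div A\|_\infty\leq\rho_*$ and $E(A)=0$. This proves Theorem \ref{th:stress}.

\section{Proof of Theorems \ref{th:full} and \ref{th:loc}}\label{s:control}

Uniqueness is given by Lemma \ref{l:uniq}. Thanks to Theorem \ref{th:stress}, the main remaining task is to control System \eqref{eq:R} by a stress. This is easy if the stress may act everywhere, and it takes more work if the stress is localized.

\subsection{Control of the full system}

Let $\bar p$ be affine in time, with $\bar p(0)=\rho_0\vartheta_0$ and $\bar p(T)=\rho_1\vartheta_1$. Starting from $(\rho_0,\rho_0v_0)$, the equations
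$$
\d_t\rho=-\div m,\qquad\d_tm=-\div F(\rho,m)-\nabla\bar p
$$
determine recursively a formal Taylor series at $t=0$, with coefficients in $C^\infty(\T^d)$. The coefficients of positive order have zero average. By Borel's lemma, there is a smooth field $m^0(t,x)$ with constant average which has the Taylor series of $m$. We put $\rho^0=\rho_0-\int_0^t\div m^0$, which is positive for small $t$. The pair $(\rho^0,m^0)$ solves the first equation exactly, and the second one up to an error which vanishes to infinite order at $t=0$. We construct $(\rho^1,m^1)$ at $t=T$ in the same way.

By \eqref{compat}, both pairs have the same constant average $(\rho^a,m^a)$. Let $\psi_0(t)$ and $\psi_1(t)$ be cut-off functions with values in $[0,1]$ and small disjoint supports, equal to $1$ near $0$ and near $T$ respectively. We set
$$
(\bar\rho,\widetilde m)=\psi_0\,(\rho^0,m^0)+\psi_1\,(\rho^1,m^1)+(1-\psi_0-\psi_1)(\rho^a,m^a),\qquad
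\bar m=\widetilde m-\nabla\Delta^{-1}(\d_t\bar\rho+\div\widetilde m).
$$
Then $\bar\rho>0$, the continuity equation holds, and $\bar m=\widetilde m$ near $t=0$ and $t=T$. The field $\d_t\bar m+\div F(\bar\rho,\bar m)+\nabla\bar p$ has zero average and vanishes to infinite order at both ends. By \eqref{antidiv}, it equals $\div R$ with $R\in C_0^\infty(W;\Sym)$, where $W=\,]0,T[\,\times\T^d$.

Theorem \ref{th:stress} now provides a smooth solution $(\rho,v,p)$ of the first two equations of \eqref{eq:full}, which takes the values $(\rho_i,v_i,\rho_i\vartheta_i)$ at the two ends. In particular $p>0$ near $t=0$ and $t=T$. Adding to $p$ a large non-negative function of time in $C_c^\infty(\,]0,T[\,)$, we get $p>0$ everywhere. It remains to put $\vartheta=p/\rho$ and to define $Q$ by the third equation of \eqref{eq:full}. Theorem \ref{th:full} is proved.

\subsection{Incompressible flows driven by a localized stress}

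Let $B\subset\T^d$ be an open cube centred at the origin, of side less than $\pi$, and let $B_0=\frac12B$. We denote by $\cP=\Id-\nabla\Delta^{-1}\div$ the Leray projector, and we fix an integer $s>d/2+1$. For $\nu\geq0$, a \emph{trajectory} on $[t_0,t_1]$ is a smooth divergence-free field $u$ with zero average such that
\begin{equation}\label{eq:NS}
\d_tu+\cP\div(u\otimes u)-\nu\Delta u=\cP\div R,\qquad R\in C_c^\infty(\,]t_0,t_1[\,\times B;\Sym).
\end{equation}
If two trajectories agree at a common endpoint, the equation shows that their time derivatives agree there too. They can therefore be concatenated.

\begin{prop}\label{p:NS}
Let $T>0$, and let $u_0,u_1$ be smooth divergence-free fields with zero average. There exist trajectories on $[0,T]$ with $u(0)=u_0$ and with $\|u(T)-u_1\|_{H^s}$ arbitrarily small. If $\nu=0$ or $u_1=0$, there exists one with $u(T)=u_1$.
\end{prop}

With a general force in place of $\div R$, results of this type are classical, and we follow the return method of \cite{Co,CF,FI,Gl}. We give the proof because we need a smooth force with zero resultant and zero torque. The standard $H^s$ energy method for the Euler and Navier-Stokes equations (see e.g. \cite{MB}) is used freely.

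\subsubsection{Step 1 -- Potential flows}

For $H\in C_c^\infty(B_0;\Sym)$, we set
$$
y_H:=\cP\div H=\div H-\nabla\phi,\qquad\hbox{where}\quad\phi=\Delta^{-1}h,\quad h=\div\div H .
$$
The tensor $y_H\otimes y_H-\nabla\phi\otimes\nabla\phi$ is symmetric and supported in $B_0$, and $\div(\nabla\phi\otimes\nabla\phi)=\frac12\nabla|\nabla\phi|^2+h\nabla\phi$. Hence
\begin{equation}\label{fH}
\cP\div(y_H\otimes y_H)=\cP f_H,\qquad\hbox{with}\quad f_H\in C_c^\infty(B),\quad\cT(f_H)=\cT(h\nabla\phi)=:\cT_H .
\end{equation}

\begin{lemma}\label{l:pot}
\begin{itemize}
\item[(i)] There exists $H\in C_c^\infty(\,]0,1[\,\times B_0;\Sym)$ such that the flow $Y$ of $y:=y_{H(t)}$ has the following property: for every $x\in\T^d$, there is $t\in\,]0,1[$ with $Y(t,x)\in B$.
\item[(ii)] There exist $H_1,\dots,H_l\in C_c^\infty(B_0;\Sym)$ such that every antisymmetric matrix $L$ can be written as $\sum_i\alpha_i\cT_{H_i}$, with $0\leq\alpha_i\lesssim|L|$.
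\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the kernel of $\Delta^{-1}$. It is even, and real-analytic on the connected set $\R^d\setminus2\pi\Z^d$. Near each lattice point $z_0$, the field $\nabla\Gamma$ is a non-zero multiple of $(z-z_0)/|z-z_0|^d$ plus a smooth function.

(i) Let $x\notin\overline{B_0}$, and suppose that $a\cdot y_H(x)=0$ for all $H$. Then the Hessian of $a\cdot\nabla\Gamma$ vanishes on $x-B_0$. By analyticity $a\cdot\nabla\Gamma$ is affine, and the singularity at the origin forces $a=0$. Thus the vectors $y_H(x)$ span $\R^d$.

Consider the group generated by the flows of the fields $y_H$. By the inverse function theorem, the orbit of any $x\notin\overline{B_0}$ contains a neighbourhood of $x$. So the connected set $\T^d\setminus\overline{B_0}$ lies in a single orbit, and this orbit meets $B$. Every point of $\T^d$ therefore has a neighbourhood which is sent into $B$ by a finite composition of flows. We extract a finite cover, and we perform the corresponding compositions one after the other, each followed by its inverse. Running each flow with a speed in $C_c^\infty(\,]0,1[\,)$ gives $H$.

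(ii) Let $\Lambda$ be an antisymmetric matrix orthogonal to all the $\cT_H$. Put $\Gamma_\Lambda(z)=\Lambda z\cdot\nabla\Gamma(z)$. This function is even, and it is smooth near $0$ because $\Lambda z\cdot z=0$. Since $\nabla\Gamma$ is odd,
$$
0=\int h\,\Lambda x\cdot\nabla\phi\,dx=\frac12\iint h(x)\,h(x')\,\Gamma_\Lambda(x-x')\,dx\,dx' .
$$
We polarize this identity in $H$ and integrate by parts. It follows that all the fourth derivatives of $\Gamma_\Lambda$ vanish near $0$, so $\Gamma_\Lambda$ is a polynomial by analyticity. But $\Gamma_\Lambda$ is unbounded near any lattice point $z_0$ with $\Lambda z_0\neq0$. Hence $\Lambda=0$, and we may choose a basis of the antisymmetric matrices among the $\cT_H$.

If $\Theta$ is diagonal with entries $\pm1$, replacing $H$ by $\Theta H(\Theta x)\Theta$ changes $\cT_H$ into $\Theta\cT_H\Theta$. The sum of these $2^d$ matrices is zero, so $-\cT_H$ is a sum of torques of reflected copies of $H$. It suffices to add these copies to the basis.
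\end{proof}

\subsubsection{Step 2 -- Stopping a slow inviscid flow}

Let $H$, $y$ and $Y$ be given by Lemma \ref{l:pot}(i). By compactness, there are a finite partition of unity $(\chi_j)$ and compact intervals $I_j\subset\,]0,1[$ of positive length such that $Y(t,\supp\chi_j)\subset B$ for $t\in I_j$. Let $\beta_j(t)$ be smooth, equal to $1$ before $I_j$ and to $0$ after $I_j$. Let $\psi\in C_c^\infty(B)$ have integral $1$.

We write $(\nabla u)_{il}=\d_iu_l$ and $\curl z=\nabla z-(\nabla z)^T$, and we introduce the operator
$$
\cL_uz:=\d_tz+u\cdot\nabla z+(\nabla u)z=\d_tz+\nabla(u\cdot z)-(\curl z)u ,
$$
which maps gradients to gradients. For small $\eps>0$, we solve on $[0,1]$ the system
\begin{equation}\label{eq:z}
\cL_uz_j=0,\quad z_j(0)=\eps\chi_ju_0,\qquad u=\cP\Bigl(\div H+\sum_j\beta_jz_j-c\,\psi\Bigr),\quad c:=\sum_j\beta_j\int z_j\,dx .
\end{equation}
To do so, we take $\Omega_j=\curl z_j$ and $c_j=\int z_j\,dx$ as unknowns. They satisfy the closed system
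$$
\d_t\Omega_j+u\cdot\nabla\Omega_j+(\nabla u)\Omega_j+\Omega_j(\nabla u)^T=0,\qquad c_j'=\int\Omega_ju\,dx,
$$
$$
u_l=y_l+\sum_{i,j}\beta_j\,\Delta^{-1}\d_i\bigl(\Omega_j-\curl(c_j\psi)\bigr)_{il}\,.
$$
With $X=\sum_j(\|\Omega_j\|_{H^s}+|c_j|)$, we have $\|u-y\|_{H^{s+1}}\lesssim X$. As for the vorticity form of the Euler equations, the energy method gives a local solution with $X'\lesssim(1+X)X$, and the higher norms obey linear estimates as long as $X$ is bounded. Since $X(0)\lesssim\eps$, for small $\eps$ the solution is smooth on $[0,1]$, and
\begin{equation}\label{est:u-y}
\|u-y\|_{L^\infty(H^{s+2})}\lesssim\eps .
\end{equation}
We then define $z_j$ by the linear equation in \eqref{eq:z}. Its curl and its integral solve the same linear equations as $\Omega_j$ and $c_j$, so \eqref{eq:z} holds.

The field $u$ has zero average, equals $\eps u_0$ at $t=0$, and vanishes near $t=1$. Since $\cL_u$ preserves gradients,
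$$
\d_tu+\cP\div(u\otimes u)=\cP\cL_uu=\cP f,\qquad f:=\cL_u(\div H-c\,\psi)+\sum_j\beta_j'z_j .
$$
In particular $\int f\,dx=0$, and $f$ is bounded uniformly in $\eps$.

We claim that $f\in C_c^\infty(\,]0,1[\,\times B)$. The support of $z_j$ is carried by the flow of $u$, which is within $C\eps$ of $Y$. It therefore lies in $B$ when $t\in I_j$. Clearly $f=0$ near $t=1$. Near $t=0$ we have $\sum_j\Omega_j=\curl u+\curl(c\,\psi)$, and $\int(\curl u)u\,dx=0$. Hence $c'=\int\curl(c\,\psi)\,u\,dx$ there. As $c(0)=0$, we get $c=0$ and $f=0$ near $t=0$, which proves the claim.

\subsubsection{Step 3 -- Cancellation of the torque}

By Lemma \ref{l:pot}(ii), we can write $-\int_0^1\cT(f)\,dt=\sum_i\alpha_i\cT_{H_i}$, with $0\leq\alpha_i\lesssim1$. Fix functions $b_i\in C_c^\infty(\,]1,2[\,)$ with disjoint supports and $\int b_i^2=1$. For $t\in[1,2]$, we set
$$
u=y:=\sum_i\sqrt{\alpha_i}\,b_i\,y_{H_i},\qquad f:=\sum_i\bigl(\sqrt{\alpha_i}\,b_i'\,\div H_i+\alpha_ib_i^2f_{H_i}\bigr).
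$$
By \eqref{fH}, the field $u$ solves the Euler equations with force $f$ on $[0,2]$. Moreover, the matrix $L(t):=\int_0^t\cT(f)$ is now compactly supported in $]0,2[$.

We store this angular momentum in a small vortex. Let $w:=\psi_*(x)\,L(t)x$, where $\psi_*\in C_c^\infty(B)$ is radial and $\int x_1^2\psi_*=1/2$. Then $w$ is divergence-free, it has zero average, and $\cT(w)=-L$. The field $u^\eps:=u+w$ solves the Euler equations with the force
$$
f+\d_tw+\div(u\otimes w+w\otimes u+w\otimes w)\ \in\ C_c^\infty(\,]0,2[\,\times B).
$$
This force has zero integral and zero torque at each time. By Lemma \ref{l:div}, $u^\eps$ is a trajectory for $\nu=0$, which goes from $\eps u_0$ to $0$.

Consequently $\eps^{-1}u^\eps(t/\eps)$ is an inviscid trajectory from $u_0$ to $0$, of duration $2\eps$. If $u^\eps$ is built from $-u_1$ instead, then $-\eps^{-1}u^\eps(2-t/\eps)$ goes from $0$ to $u_1$. Leaving the fluid at rest in between, we obtain Proposition \ref{p:NS} for $\nu=0$.

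\subsubsection{Step 4 -- The viscous case}

Let $\nu>0$, and let $\bar u$ be one of the two fast trajectories above. Then $\|\bar u\|_{L^\infty(H^{s+1})}\lesssim\eps^{-1}$. Since $\Delta y_H=\cP\div\Delta H$ and $\Delta w=\cP\div(2Dw)$, the viscous terms due to $y$ and $w$ can be included in the stress. By \eqref{est:u-y}, the field $\bar u$ then solves \eqref{eq:NS} up to an error which is bounded in $H^s$, uniformly in $\eps$. The exact solution $u$ with the same initial value and the same stress satisfies
$$
\frac d{dt}\|u-\bar u\|_{H^s}\lesssim\bigl(\eps^{-1}+\|u-\bar u\|_{H^s}\bigr)\|u-\bar u\|_{H^s}+1 .
$$
For small $\eps$, it thus exists on the whole interval of length $2\eps$, and $\|u-\bar u\|_{H^s}\lesssim\eps$. We can therefore go, as quickly as we wish, from $u_0$ to any neighbourhood of $0$, and from $0$ to any neighbourhood of $u_1$.

To conclude, it suffices to prove that, for any $T>0$, a smooth datum which is small enough in $H^s$ can be driven exactly to $0$ in time $T$. We use the time iteration of Lebeau and Robbiano \cite{LR} (see also the survey \cite{Ma}).

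Let $X_N$ be the space of divergence-free fields with frequencies in $\{0<|\xi|\leq N\}$, and let $\cP_N$ be the orthogonal projector onto $X_N$. Take $\chi\in C_c^\infty(B)$, non-negative and equal to $1$ on $B_0$. The operator $z\mapsto-\cP_N\div(\chi Dz)$ is symmetric on $X_N$. By Proposition \ref{p:spectral}, its quadratic form satisfies
$$
\int\chi|Dz|^2\gtrsim e^{-CN}\|Dz\|_{L^2}^2\gtrsim e^{-CN}\|z\|_{L^2}^2 .
$$
Inverting it, we obtain linear maps $\mathcal R_N:X_N\to C^\infty(\T^d;\Sym)$, with values supported in $\supp\chi$, such that
$$
\cP_N\div\mathcal R_Nz=z,\qquad\|\mathcal R_Nz\|_{H^j}\leq C_j\,e^{aN}\|z\|_{L^2}\quad\hbox{for all }j,
$$
where $a>0$ does not depend on $j$ or $N$.

Set $N_n=(3/2)^nN_0$, $T_n=(4/5)^nT/10$ and $t_n=\sum_{i<n}T_i$, so that $t_n\to T/2$. Let $\beta$ be a smooth function going from $1$ to $0$, with $\beta'\in C_c^\infty(\,]0,1/2[\,)$, and let $\beta_n(t)=\beta((t-t_n)/T_n)$. On $[t_n,t_{n+1}]$ we apply the stress
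$$
R(t)=\beta_n'(t)\,\mathcal R_{N_n}e^{\nu(t-t_n)\Delta}\cP_{N_n}u(t_n).
$$
Put $\eps_n=\|u(t_n)\|_{H^s}$, and let $u_L$ solve the Stokes equations with this stress and with datum $u(t_n)$. Then $\|u_L\|_{L^\infty(H^s)}\lesssim e^{aN_n}\eps_n$. Moreover $\cP_{N_n}u_L=\beta_n\,e^{\nu(t-t_n)\Delta}\cP_{N_n}u(t_n)$. On the second half of the interval, $u_L$ is thus a free solution which has only frequencies above $N_n$.

If $e^{aN_n}\eps_n$ is small, a fixed point argument in Duhamel's formula shows that $u$ exists on $[t_n,t_{n+1}]$, with $\|u-u_L\|_{L^\infty(H^s)}\lesssim(e^{aN_n}\eps_n)^2$. Therefore
$$
\eps_{n+1}\leq Ce^{aN_n-\nu N_n^2T_n/2}\,\eps_n+Ce^{2aN_n}\eps_n^2 .
$$
We choose $N_0$ large, so that in particular $\nu N_nT_n/2\geq\nu N_0T/20\geq5a$. If $\eps_n\leq e^{-6aN_n}$, we get $\eps_{n+1}\leq2Ce^{-10aN_n}\leq e^{-6aN_{n+1}}$. This bound therefore holds for all $n$, provided that it holds for $n=0$.

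It follows that, as $t\to T/2$, the stress $R$ tends to $0$ with all its derivatives, and $u$ tends to $0$ in $H^s$. Since $\nabla u$ is bounded, the energy estimates show that $u$ is bounded in every $H^j$. By interpolation it tends to $0$ in every $H^j$, and by the equation so do its time derivatives. Extending $u$ and $R$ by zero, we obtain a trajectory on $[0,T]$. Proposition \ref{p:NS} is proved.

\subsection{Control of the zero-Mach number system}

Let $\nu=\mu(1)$, and let $c$ be the common average of $u_0$ and $u_1$. We may assume that $0\in\omega$. We choose the cube $B$ and a time $T'<T/2$ so small that $\overline B+tc\subset\omega$ for $|t|\leq T'$. We also take $s$ so large that $H^s\hookrightarrow C^j$.

We apply Proposition \ref{p:NS} twice, in frames moving with velocity $c$ which coincide with the fixed frame at $t=0$ and at $t=T$ respectively. On $[0,T']$ we drive $u_0$ to $c$. On $[T',T-T']$ we keep $u=c$. On $[T-T',T]$ we drive $c$ to within $\eps$ of $u_1$ in $C^j$, and exactly to $u_1$ if $\nu=0$ or $u_1=c$.

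With the associated pressure $\bar p$, the triplet $(1,u,\bar p)$ solves \eqref{eq:R} for some $R\in C_c^\infty(\,]0,T[\,\times\omega;\Sym)$. Let $W$ be an open neighbourhood of $\supp R$, relatively compact in $]0,T[\,\times\omega$. Theorem \ref{th:stress} gives a smooth solution $(\rho,v,\Pi)$ of the first two equations of \eqref{eq:zM}, with $(\rho-1,v-u)\in C_0^\infty(W)$. We put $\vartheta=1/\rho$ and
$$
Q:=C_p\,\div v-\div(k\nabla\vartheta).
$$
This function has zero average, and it vanishes outside $W$. Theorem \ref{th:loc} follows.

\appendix
\section{Proof of Lemma \ref{l:uniq}}

We consider two smooth solutions with the same data and the same $Q$, and we denote differences by $\delta$. Coefficients are those of the first solution. The symbol $O(\cdot)$ refers to pointwise bounds, with constants depending on both solutions.

For System \eqref{eq:full} the argument is classical (see \cite{Se}). Set $D_t=\d_t+v\cdot\nabla$ and $Y=|\delta\rho|+|\delta v|+|\delta\vartheta|$. Then
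\begin{align*}
D_t\delta\rho+\rho\,\div\delta v&=O(Y),\\
\rho D_t\delta v+\vartheta\nabla\delta\rho+\rho\nabla\delta\vartheta-\div\delta S&=O(Y),\\
C_v\rho D_t\delta\vartheta+\rho\vartheta\,\div\delta v-\div\delta(k\nabla\vartheta)&=O\bigl(Y+\mu|(D\delta v)^\circ|+\zeta|\div\delta v|\bigr).
\end{align*}
We multiply these equations by $\vartheta\,\delta\rho/\rho$, $\delta v$ and $\delta\vartheta/\vartheta$ respectively, add them and integrate. The first-order coupling terms combine into $\vartheta\,\div(\delta\rho\,\delta v)+\rho\,\div(\delta\vartheta\,\delta v)$, whose integral is bounded by $C\|Y\|_{L^2}^2$. The second-order terms produce the dissipation
$$
\int\Bigl(2\mu|(D\delta v)^\circ|^2+\zeta|\div\delta v|^2+\frac k\vartheta|\nabla\delta\vartheta|^2\Bigr).
$$
Each coefficient is either identically zero or bounded below, so the remaining terms are bounded by $C\int Y\bigl(Y+\mu|(D\delta v)^\circ|+\zeta|\div\delta v|+k|\nabla\delta\vartheta|\bigr)$. Young's and Gronwall's inequalities give $Y=0$.

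For System \eqref{eq:zM} we use the change of velocity of \cite{DL,FL}. Let $a(\rho)$ be a primitive of $\kappa(\rho):=k(1/\rho)/(C_p\rho)>0$, and let $u:=v+\rho^{-1}\nabla a$. Then $\div u=Q/C_p$, and
$$
\d_t\rho+\div(\rho u)-\Delta a=0,\qquad\rho D_tu+\nabla(\Pi-\d_ta)-\div S=(\div v)\nabla a+v\cdot\nabla\nabla a .
$$
In particular $\div\delta u=0$. Hence $\d_t\delta\rho-\kappa\Delta\delta\rho=O(|\delta\rho|+|\nabla\delta\rho|+|\delta u|)$, and for some $c>0$
$$
\frac d{dt}\|\delta\rho\|_{H^1}^2+c\,\|\delta\rho\|_{H^2}^2\lesssim\|\delta\rho\|_{H^1}^2+\|\delta u\|_{L^2}^2 .
$$
Next we test the difference of the momentum equations against $\delta u$. The gradient terms disappear, and $\|\delta v-\delta u\|_{H^1}\lesssim\|\delta\rho\|_{H^2}$. After absorbing the viscous cross term in $\int\mu|D\delta u|^2$, we get
$$
\frac d{dt}\int\rho|\delta u|^2\lesssim\|\delta u\|_{L^2}^2+\|\delta\rho\|_{H^2}^2 .
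$$
We add a large multiple of the previous inequality and apply Gronwall's inequality. This gives $\delta\rho=0$ and $\delta u=0$, whence $\delta v=0$ and $\nabla\delta\Pi=0$.

\end{document}
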